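\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Lefschetz degeneracy and Kodaira dimension]{Lefschetz degeneracy, Kodaira dimension\\ and a sharp form of Thurston's construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact K\"ahler surface carries a symplectic form violating the Hard Lefschetz Theorem if and only if it is irregular and of general type. The main tool is a new construction of symplectic forms on fibered 4--manifolds, in which the fibers may have zero or negative area. It shows that for Lefschetz fibrations with irreducible fibers of genus at least two, volume is the only obstruction in the limit of a large base. We also give one manifold of Kodaira dimension one which settles both questions left open by Baldridge and Li.
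\end{abstract}

\maketitle

\section{Introduction}

A minimal symplectic 4--manifold $(X,\omega)$ which is not rational or ruled has Kodaira dimension $0$, $1$ or $2$, according as its canonical class is torsion, non-torsion of square zero, or of positive square. For K\"ahler surfaces this agrees with the holomorphic Kodaira dimension. Baldridge and Li \cite{BL} refined the geography problem in Kodaira dimension one by the following invariants.

\begin{definition}
The \emph{Lefschetz pairing} of $(X,\omega)$ is the skew form $Q_\omega(\alpha,\beta)=\int_X\alpha\wedge\beta\wedge\omega$ on $H^1(X;\R)$. The \emph{degeneracy} $d(X,\omega)$ is the dimension of its kernel. The \emph{nullity} $n(X)$ is the dimension of the space of classes whose product with every element of $H^1(X;\R)$ is zero.
\end{definition}

The Hard Lefschetz Theorem says that $d=0$ for a K\"ahler form. The last section of \cite{BL} asks how far $d$ depends on $\omega$, and whether $(\sigma,b_1,n)=(0,3,1)$ occurs.

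The first question has a history. Answering a question of Khesin and McDuff, Yan \cite{Yan} used Gompf's construction \cite{Go} to find 4--manifolds on which $d$ jumps in a family. Cho \cite{Cho} asked whether a K\"ahler manifold can carry a symplectic form for which Hard Lefschetz fails, and gave an example in real dimension six. We know of no earlier example on a K\"ahler surface. Our main theorem finds all of them. Symplectic forms are always required to induce the given orientation.

\begin{theorem}\label{main}
For a compact K\"ahler surface $X$ the following are equivalent.
\begin{enumerate}
\item Some symplectic form on $X$ has positive degeneracy.
\item Some symplectic form deformation equivalent to a K\"ahler form has positive degeneracy.
\item $X$ is of general type and $b_1(X)>0$.
\end{enumerate}
\end{theorem}

These forms tame no complex structure. Indeed a taming form has $Q_\omega(\re\theta,\im\theta)>0$ for each holomorphic 1--form $\theta\neq0$, and so has $d=0$. They therefore lie outside the classes studied by Dr\u aghici \cite{Dr} and by Li and Ning \cite{LN}.

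To find them we need new symplectic classes. The set of all such classes is known when $b^+=1$ \cite{LL}, but only in scattered cases when $b^+>1$; see \cite{Li,DL}. The basic source is the theorem of Thurston \cite{Th} and Gompf \cite{GS}. If $F$ is dual to the fiber of a Lefschetz fibration and $c$ is positive on all fiber components, then $c+tF$ is symplectic for large $t$. We show that positivity on the fiber is not needed.

\begin{theorem}\label{thurston}
Let $X$ be a surface bundle or a Lefschetz fibration over a closed oriented surface, with irreducible fibers of genus at least two. Let $a,b\in H^2(X;\R)$ satisfy $a\cdot F=0$ and $a^2+2\,b\cdot F>0$. Then
\[
a+\eps b+\eps^{-1}F
\]
is the class of a symplectic form for all small $\eps>0$.
\end{theorem}

The square of this class tends to $a^2+2\,b\cdot F$, so the inequality is just the volume condition. The case $a=0$ is the theorem of Thurston and Gompf. Together with the case $b=0$ it gives, for any class $c$:
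\begin{quote}
$c+tF$ is symplectic for all large $t$ if and only if its square is positive for all large $t$.
\end{quote}
This fails in genus one. On $E(3)$, Taubes' constraints forbid a symplectic form with $[\omega]\cdot F=0$. In genus at least two, Theorem~\ref{thurston} even allows fibers of negative area. A comparable phenomenon for surfaces of negative square was found by Li and Usher \cite{LU}.

Theorem~\ref{thurston} also applies in the setting of \cite{BL}.

\begin{theorem}\label{null}
There is a minimal symplectic 4--manifold of Kodaira dimension one with $(\sigma,b_1,n)=(0,3,1)$. It carries symplectic forms of degeneracy $1$ and of degeneracy $3$.
\end{theorem}

We do not determine the whole symplectic cone of these manifolds. Nor do we make progress on the Bogomolov--Miyaoka--Yau inequality, which is the other problem behind \cite{BL}.

\section{Two lemmas}

The first lemma is a case of Gromov's $h$--principle for symplectic immersions \cite[3.4.2]{Gr}. We give a direct proof by the twisting method of Nash and Gromov.

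\begin{lemma}\label{disc}
Let $(V,\varpi)$ be a symplectic vector space of dimension at least four, and let $P$ be an oriented closed disc. Suppose $\phi\colon P\to V$ has $\phi^*\varpi>0$ near $\partial P$ and $\int_P\phi^*\varpi>0$. Then some $\phi'\colon P\to V$ agrees with $\phi$ near $\partial P$ and has $\phi'^*\varpi>0$ everywhere.
\end{lemma}

\begin{proof}
Use polar coordinates $(s,\vartheta)$ with $0\le s\le1$, and put $\ell_s=\phi(s,\cdot)$. Let $A(\ell)$ be the symplectic area enclosed by a loop $\ell$. For $s$ near $1$ the loop $\ell_s$ is immersed, and both $A(\ell_s)$ and its derivative are positive.

The function $A$ is a quadratic form of infinite positive index, so $\{A>0\}$ is connected. Loops which are not immersed have codimension $\dim V-1\ge3$. We can thus change $\phi$ away from $\partial P$ so that it is a positive linear map near $s=0$, and every $\ell_s$ with $s>0$ is immersed with $A(\ell_s)>0$. Next multiply $\phi$ by a positive function of $s$, constant near $0$ and equal to $1$ near $1$, to arrange that $\frac{d}{ds}A(\ell_s)>0$ for all $s>0$. Now $\phi^*\varpi>0$ except when $s$ lies in a compact subset of some interval $(s_0,s_1)$ with $0<s_0<s_1<1$.

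An immersed loop is isotropic, and its symplectic normal bundle is trivial of rank at least two. The isotropic neighborhood theorem, with parameter $s\in[s_0,s_1]$, gives immersions
\[
\psi_s\colon S^1\times\{z=x+iy:|z|<\delta\}\to V,\qquad \psi_s(\cdot,0)=\ell_s,\quad \psi_s^*\varpi=dx\wedge dy .
\]
Regard them as one map $\psi(s,\vartheta,z)$. Since $\psi^*\varpi$ is closed,
\[
\psi^*\varpi=dx\wedge dy+ds\wedge\bigl(h(s)\,d\vartheta+dK\bigr)
\]
for a function $K(s,\vartheta,z)$, where $2\pi h(s)=\frac{d}{ds}A(\ell_s)>0$. Put $k=K|_{z=0}$, so that $\phi^*\varpi=(h+\partial_\vartheta k)\,ds\wedge d\vartheta$.

Choose a constant $C>\max|k|$. Choose a cutoff $0\le\chi(s)\le1$, supported in $(s_0,s_1)$ and equal to $1$ wherever $\phi^*\varpi\le 0$. For large $N$ let
\[
z(s,\vartheta)=N^{-1/2}\chi(s)\sqrt{2(k+C)}\;e^{iNs},\qquad \phi'=\psi\bigl(s,\vartheta,z(s,\vartheta)\bigr),
\]
and let $\phi'=\phi$ for other $s$. Then $z^*(dx\wedge dy)=-\chi^2\,\partial_\vartheta k\;ds\wedge d\vartheta$, while $z$ and $\partial_\vartheta z$ are $O(N^{-1/2})$. Hence
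\[
\phi'^*\varpi=\Bigl(\chi^2h+(1-\chi^2)(h+\partial_\vartheta k)+O(N^{-1/2})\Bigr)ds\wedge d\vartheta ,
\]
which is positive for large $N$.
\end{proof}

The second lemma is standard; compare \cite[Proposition 3.3]{DP}.

\begin{lemma}\label{kahler}
Let $Z$ be a compact analytic set of dimension at most one in a complex surface. Let $\eta$ be a closed real $(1,1)$--form with positive integral over each one-dimensional component of $Z$. Then $\eta+dd^c\varphi$ is K\"ahler near $Z$ for some smooth function $\varphi$.
\end{lemma}

\begin{proof}
Let $C$ be the one-dimensional part of $Z$. Let $R$ consist of the singular points of $C$ and the isolated points of $Z$. By cutting off local potentials we may assume that $\eta$ is K\"ahler near $R$.

On the normalization of $C$ choose $\psi$ with $\eta+dd^c\psi>0$. Let $\rho$ be smooth off $R$ and equal to $\log|x-p|^2$ in coordinates near each $p\in R$. For small $\delta>0$ we still have $\eta+dd^c(\psi+\delta\rho)>0$ on $C\setminus R$. Take a regularized maximum of $\psi+\delta\rho$ and a very negative constant. The result is constant near $R$, and it extends to a smooth function $\varphi_0$ on the surface which is constant near $R$. The form $\eta+dd^c\varphi_0$ is positive on the tangent lines of $C\setminus R$ and K\"ahler near $R$.

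Let $\varsigma$ be a section of a Hermitian line bundle defining the reduced curve $C$. Along $C$ the form $dd^c|\varsigma|^2$ is semipositive, and along $C\setminus R$ its kernel is exactly $TC$. Add to $\varphi_0$ a large multiple of $|\varsigma|^2$, cut off so as to vanish near the isolated points of $Z$.
\end{proof}

\section{Fibered manifolds}

For Theorem~\ref{main} we must allow arbitrary singular fibers.

\begin{definition}
A \emph{fibered manifold} is a closed connected oriented 4--manifold $X$ with a smooth surjection $f\colon X\to B$ to a closed oriented surface, such that:
\begin{itemize}
\item the fibers are connected and the set $S$ of critical values is finite;
\item over a disc about each $s\in S$, the map $f$ is holomorphic for complex structures inducing the given orientations.
\end{itemize}
A component of $f^{-1}(s)$ is \emph{fixed} if every holomorphic 2--form defined near $f^{-1}(s)$ vanishes at all points of that component.
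\end{definition}

We write $g$ for the genus of a regular fiber and $F$ for its Poincar\'e dual. On each fiber $\Phi$ the dualizing sheaf has $h^0(\Phi,K_\Phi)=g$. So every section of $K_\Phi=K_X|_\Phi$ extends to a holomorphic 2--form near $\Phi$. In particular a reduced irreducible fiber is not fixed when $g>0$. Lefschetz fibrations are fibered manifolds \cite[\S2]{DS}, so Theorem~\ref{thurston} is a special case of the next result.

\begin{theorem}\label{general}
Let $X$ be a fibered manifold with $g\ge2$. Let $a,b\in H^2(X;\R)$, where $a$ vanishes on every component of every fiber and $a^2+2\,b\cdot F>0$. Assume that either
\begin{enumerate}
\item[(i)] $a^2>0$, and $b$ is positive on every fixed component; or
\item[(ii)] $a^2\le0$, and $b$ is positive on every component of every singular fiber.
\end{enumerate}
Then $a+\eps b+\eps^{-1}F$ is represented by a symplectic form for all small $\eps>0$. If $X$ is K\"ahler and $f$ is holomorphic, this form is deformation equivalent to a K\"ahler form.
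\end{theorem}

\begin{proof}
Put $m=b\cdot F$. The form will be
\begin{equation}\label{form}
\omega_\eps=\beta+\eps\gamma+\eps^{-1}f^*\sigma ,
\end{equation}
where $\beta$ represents $a$ and restricts to zero on the fibers, $\gamma$ represents $b$, and $\sigma$ is an area form on $B$ of total area one. Then $\beta\wedge f^*\sigma=0$, and so
\begin{equation}\label{square}
\omega_\eps^2=\bigl(\beta^2+2f^*\sigma\wedge\gamma\bigr)+2\eps\,\beta\wedge\gamma+\eps^2\gamma^2 .
\end{equation}
We first adjust $\beta$ so that the term in parentheses has positive integral along each fiber. We then adjust $\gamma$ to make it positive pointwise.

We use the following fact twice. A smooth family of exact 2--forms on the regular fibers, zero near $S$, is the fiberwise restriction of $d\lambda$ for a 1--form $\lambda$ on $X$ which is zero near the singular fibers. To see this, apply the Green's operator of a family of metrics on the fibers.

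\medskip\noindent\textbf{Forms which vanish on the fibers.}
For $s\in S$ choose a holomorphic 2--form $\Omega_s$ near $f^{-1}(s)$. In case (i) take a nonzero one which vanishes identically only on the fixed components. In case (ii) take $\Omega_s=0$.

A small tube around $f^{-1}(s)$ retracts to that fiber, so both $a$ and $\re\Omega_s$ are exact on it. Hence $a$ has a representative $\beta$ which equals $\re\Omega_s$ near $f^{-1}(s)$. By the fact above we may also assume that $\beta$ restricts to zero on every fiber.

Let $\mathcal H$ be the flat bundle over $B\setminus S$ with fibers $H^1(f^{-1}(w);\R)$. Give it the parallel symplectic form $\varpi$ equal to $-2$ times the cup product. If $\tilde v$ is a lift of $v\in T_wB$, then $\iota_{\tilde v}\beta$ restricts to a closed 1--form on the fiber, independent of the lift. Its class $\xi(v)$ defines a closed $\mathcal H$--valued 1--form $\xi$. Over a disc we may write $\xi=d\phi$, with $\phi$ a map to a symplectic vector space of dimension $2g\ge4$.

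Let $\tau=f_*(\beta^2)$ be the integral of $\beta^2$ along the fibers. In local coordinates on $B$, the identity
\[
(dw_1\wedge\alpha_1+dw_2\wedge\alpha_2)^2=-2\,dw_1\wedge dw_2\wedge\alpha_1\wedge\alpha_2
\]
gives
\[
\tau=\phi^*\varpi,\qquad \int_B\tau=a^2 .
\]

Let $u$ be a compactly supported section of $\mathcal H$. Choose a 1--form $\tilde u$ on $X$, zero near the singular fibers, whose restrictions to the fibers are closed and represent $u$. Then $\beta+d\tilde u$ again vanishes on the fibers, and $\phi$ is replaced by $\phi+u$. We may therefore make any compactly supported change in the local maps $\phi$.

\medskip\noindent\textbf{The sign of $\tau$.}
We claim the following. Let $B'\subset B\setminus S$ be a compact connected subsurface with $\tau>0$ near $\partial B'$ and $\int_{B'}\tau>0$. Then we can make $\tau>0$ on $B'$ by a change supported in its interior.

Choose a graph $\Gamma\subset B'$ which contains $\partial B'$ and whose complement is an open disc. Make $\phi$ a positive linear map near each interior vertex. Along each interior edge, perturb $\phi$ relative to the ends so that its derivative $\dot\phi$ along the edge is nowhere zero. Then choose its normal derivative $\nu$ so that $\varpi(\dot\phi,\nu)>0$, which is a nonempty convex condition. Now $\tau>0$ near $\Gamma$, and $\int_{B'}\tau$ has not changed. Lemma~\ref{disc}, applied to the complement of a thin neighborhood of $\Gamma$, proves the claim. The claim also holds with all signs reversed.

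In case (i), $\tau>0$ on a punctured neighborhood of $S$. Take for $B'$ the complement of small discs about $S$. We obtain
\begin{equation}\label{pos}
\tau>0\quad\text{on }B\setminus S.
\end{equation}

In case (ii) we have $2m>-a^2\ge 0$. We may assume that $\beta$ also vanishes over a neighborhood of some regular value $s'$. Choose small discs about $s'$ and the points of $S$. Change $\phi$ near each boundary circle, as along the edges above, so that $\tau<0$ on it. For the disc about $s'$ use a loop which encloses positive area. By scaling these changes, those near $S$ much more than the one near $s'$, we arrange that $\tau$ has positive integral over the union of the discs, and that $|\tau|$ has arbitrarily small integral there. The integral of $\tau$ over the complement is then negative, so we can make $\tau<0$ on the complement. Thus the negative part $\tau_-$ of $\tau$ can be made to satisfy
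\begin{equation}\label{neg}
\int_B\tau_-<2m .
\end{equation}

\medskip\noindent\textbf{The choice of $\sigma$.}
The second cohomology of a small tube around $f^{-1}(s)$ is spanned by the classes of holomorphic discs transverse to the components. So $b$ has a representative $\gamma_0$ which is of type $(1,1)$ near the singular fibers. By Lemma~\ref{kahler} and the hypothesis on $b$, we may take $\gamma_0$ to be K\"ahler on an open set $V_s$ containing the zeros of $\Omega_s$ in $f^{-1}(s)$.

Choose closed discs $\Delta_s$ about the points $s\in S$, so small that over $\Delta_s$ we have $\beta=\re\Omega_s$, the form $\gamma_0$ has type $(1,1)$, and all zeros of $\Omega_s$ lie in $V_s$. We claim that there is an area form $\sigma$ of total area one with
\begin{align}
\beta^2+2f^*\sigma\wedge\gamma_0&>0\quad\text{on }f^{-1}(\Delta_s)\setminus V_s,\label{local}\\
\tau+2m\sigma&>0\quad\text{on }B\setminus S.\label{mean}
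\end{align}

In case (ii), condition \eqref{local} is empty, and \eqref{mean} can be solved by \eqref{neg}.

In case (i), $\beta^2>0$ on the compact set in \eqref{local}, so \eqref{local} holds if $\sigma$ is small on $\Delta_s$. At points of $V_s$ over $\Delta_s\setminus\{s\}$ the same inequality holds automatically, since $\beta^2\ge0$ and $\gamma_0$ is K\"ahler there. Integrating along the fibers gives \eqref{mean} on $\Delta_s\setminus\{s\}$. If $m\ge0$, any extension of $\sigma$ satisfies \eqref{mean}, by \eqref{pos}. If $m<0$, we need $\sigma<\tau/2|m|$ outside the discs. This is compatible with total area one when the discs are small, because $\int_B\tau=a^2>2|m|$.

\medskip\noindent\textbf{The choice of $\gamma$.}
Let $\mu$ be a smooth family of area forms of total area one on the regular fibers. Since $\sigma$ has no zeros, the equation
\[
\beta^2+2f^*\sigma\wedge\gamma_1=f^*(\tau+2m\sigma)\wedge\mu
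\]
defines a family $\gamma_1$ of 2--forms on the regular fibers, each with integral $m$. The right side is positive by \eqref{mean}.

Let $\rho\colon B\to[0,1]$ be supported in the discs $\Delta_s$ and equal to $1$ on smaller open discs $\Delta_s'$. On each fiber, $\rho\gamma_0+(1-\rho)\gamma_1$ differs from $\gamma_0$ by an exact form. It is therefore the fiberwise restriction of a closed form $\gamma$ which represents $b$ and equals $\gamma_0$ over each $\Delta_s'$. Put $V=\bigcup_s\bigl(V_s\cap f^{-1}(\Delta'_s)\bigr)$. By \eqref{local} and convexity,
\[
\beta^2+2f^*\sigma\wedge\gamma>0\quad\text{on the compact set }X\setminus V .
\]
So \eqref{square} is positive on $X\setminus V$ for small $\eps$. On $V$ we have $\beta\wedge\gamma=0$ by type, $\beta^2\ge0$, $f^*\sigma\wedge\gamma\ge0$ and $\gamma^2>0$. Hence $\omega_\eps$ is symplectic.

\medskip\noindent\textbf{The deformation.}
Suppose $f$ is holomorphic and $\kappa$ is a K\"ahler form. Choose $t_0$ so that $\gamma'=\gamma+t_0\kappa$ tames the complex structure. The last paragraph applies with $\gamma+t\kappa$ in place of $\gamma$, uniformly for $0\le t\le t_0$.

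Next keep $\gamma'$ and replace $\beta$ by $r\beta$, for $0\le r\le1$. Over the discs $\Delta_s'$ the form $\gamma'$ is K\"ahler, and \eqref{square} is positive as it was on $V$. Over their complement, $r^2\beta^2+2f^*\sigma\wedge\gamma'$ is positive for $r=0$ and $r=1$, hence for all $r$. So the whole path is symplectic for small $\eps$. It ends at $\eps\gamma'+\eps^{-1}f^*\sigma$, which tames the complex structure and is joined to $\kappa$ by a segment of taming forms.
\end{proof}

\section{Examples on surfaces of general type}

We begin with an example that can be checked by hand. Let $\Sigma$ and $\Sigma'$ have genus two, with area forms $\omega_\Sigma$ and $\omega_{\Sigma'}$ of total area one. Take closed 1--forms $\alpha_1,\dots,\alpha_4$ on $\Sigma$ and $\beta_1,\dots,\beta_4$ on $\Sigma'$, supported in thin annuli about standard systems of curves. Number them so that the only pairs with overlapping supports are those with
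\[
\alpha_1\cdot\alpha_2=\alpha_3\cdot\alpha_4=1,\qquad \beta_2\cdot\beta_3=\beta_4\cdot\beta_1=1 .
\]
The four forms $\alpha_i\wedge\beta_i$ have disjoint supports. So
\[
\omega=\omega_\Sigma+\omega_{\Sigma'}+\sum_i\alpha_i\wedge\beta_i
\]
has the same square as the product form. For $u\in H^1(\Sigma)$ and $v\in H^1(\Sigma')$, the class $u+v$ lies in the kernel of $Q_\omega$ exactly when
\[
u=\sum_i(v\cdot\beta_i)\,\alpha_i\quad\text{and}\quad v=-\sum_i(u\cdot\alpha_i)\,\beta_i .
\]
One solution is $u=\alpha_1-\alpha_3$, $v=\beta_4-\beta_2$.

Now let $X$ be any surface of general type with $q=\frac12b_1>0$. It need not be minimal. Since $\chi(\mathcal O_X)\ge1$, we have $p_g\ge q$. There are two cases, according to the dimension of the Albanese image. For the facts about surfaces used here, see \cite{BHPV}.

\begin{proposition}\label{albone}
If the Albanese image of $X$ is a curve, then some symplectic form deformation equivalent to a K\"ahler form has $Q_\omega=0$.
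\end{proposition}

\begin{proof}
The Albanese map is a fibration $f\colon X\to B$ over a curve of genus $q$. Its fibers are connected of genus at least two, and $H^1(X;\R)=f^*H^1(B;\R)$. Thus
\begin{equation}\label{base}
Q_\omega=([\omega]\cdot F)\times(\text{intersection form of }B),
\end{equation}
and we need a form with $[\omega]\cdot F=0$.

We use a theorem of Konno \cite{Ko}. For a fiber $\Phi$ of a relatively minimal fibration of genus at least two, the fixed part of $|K_\Phi|$ is supported on exceptional sets of surface singularities. In particular it does not contain every component of $\Phi$. A component which is not fixed on the minimal model of $X$ has a strict transform which is not fixed on $X$. So the fixed components form a proper subset of each fiber.

By Zariski's lemma their intersection form is negative definite. Hence some real combination $b$ of the fixed components is positive on each of them, and $b\cdot F=0$. Let $a=[\re\Omega]$ for a nonzero holomorphic 2--form $\Omega$. Then $a$ vanishes on all curves and $a^2>0$. Theorem~\ref{general}(i) gives a form with $[\omega]\cdot F=\eps\,b\cdot F=0$.
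\end{proof}

In the other case we add to $\re\Omega$ a small $(1,1)$--form. For a K\"ahler $(1,1)$--form this is Dr\u aghici's construction \cite{Dr}. The point here is that positivity is only needed near the zeros of $\Omega$.

\begin{proposition}\label{albtwo}
Suppose the Albanese image of $X$ is a surface. Let $\theta$ be a holomorphic 1--form outside a certain countable union of proper subspaces. Then there is a symplectic form $\omega$, deformation equivalent to a K\"ahler form, such that $\re\theta$ and $\im\theta$ lie in the kernel of $Q_\omega$.
\end{proposition}

\begin{proof}
The holomorphic 1--forms which restrict to zero on an irreducible curve $C$ are those with $\int_Ci\theta\wedge\bar\theta=0$. They form a subspace which depends only on the homology class of $C$. Choose $\theta\neq0$ outside all such subspaces that are proper. If $\theta$ restricts to zero on a curve, then so does every holomorphic 1--form.

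In what follows $\theta'$ ranges over all holomorphic 1--forms. The forms $\theta\wedge\theta'$ span a space of dimension at most $q-1<p_g$. So there is a holomorphic 2--form $\Omega\ne0$ with
\begin{equation}\label{twozero}
\int_X\bar\Omega\wedge\theta\wedge\theta'=0\quad\text{for all }\theta' .
\end{equation}
Let $C_1,\dots,C_r$ be the components of its zero set, and put
\[
W=\bigl\{[\,i\theta\wedge\bar\theta'+i\theta'\wedge\bar\theta\,]\bigr\}\subset H^{1,1}(X;\R).
\]

We claim that some real $(1,1)$--class $\eta$ is orthogonal to $W$ and positive on every $C_j$. If not, separation of convex sets gives numbers $c_j\ge0$, not all zero, such that $D=\sum c_j[C_j]$ lies in $W$. Every element of $W$ is orthogonal to $[i\theta\wedge\bar\theta]$. So $\theta$ restricts to zero on each $C_j$ with $c_j>0$, and hence all holomorphic 1--forms do. Thus $D$ is orthogonal to $W$, which gives $D^2=0$. Also $D$ is orthogonal to
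\[
h=[\,i\theta_1\wedge\bar\theta_1+i\theta_2\wedge\bar\theta_2\,]
\]
for any holomorphic 1--forms $\theta_1,\theta_2$. Choose them with $\theta_1\wedge\theta_2\neq0$, so that $h^2>0$. Since $D\ne0$, the Hodge index theorem gives $D^2<0$. This contradiction proves the claim.

By Lemma~\ref{kahler}, represent $\eta$ by a $(1,1)$--form which is K\"ahler near $\bigcup C_j$. Then $\omega=\re\Omega+\eps\eta$ satisfies
\[
\omega^2=(\re\Omega)^2+\eps^2\eta^2>0
\]
for small $\eps$. The same holds uniformly along the segment from $\eta$ to a K\"ahler form $\kappa$, and the forms $t\re\Omega+\eps\kappa$ are symplectic for all $t$. So $\omega$ deforms to a K\"ahler form.

Finally, $\int\omega\wedge\theta\wedge\theta'=0$ by \eqref{twozero}, and $\int\omega\wedge\theta\wedge\bar\theta'=0$ because $\eta$ is orthogonal to $W$. Hence $\theta$ is in the kernel of the complexified pairing.
\end{proof}

\section{Proof of Theorem \ref{main}}

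Propositions \ref{albone} and \ref{albtwo} show that (3) implies (2), and clearly (2) implies (1). A surface with $b_1=0$ has $d=0$. It remains to show that $Q_\omega$ is nondegenerate for every symplectic form on a K\"ahler surface $X$ with $b_1>0$ and Kodaira dimension at most one.

\medskip\noindent\textbf{The case $p_g=0$.}
Any two holomorphic 1--forms have zero product. So the Albanese image is a curve and \eqref{base} holds. Since $b^+=1$, a nonzero class of square zero cannot be orthogonal to a class of positive square. Hence $[\omega]\cdot F\neq0$.

\medskip\noindent\textbf{The case $p_g>0$.}
The minimal model $X_0$ is a complex torus or a properly elliptic surface. Write $[\omega]=a+\sum e_iE_i$, where $a\in H^2(X_0;\R)$ and the $E_i$ are the exceptional classes. Then $a^2>0$, and $Q_\omega$ depends only on $a$. For a torus, the Pfaffian of $Q_\omega$ is a nonzero multiple of $a^2$, and we are done.

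Suppose $f\colon X_0\to B$ is properly elliptic. Its canonical class $K_0$ is a positive rational multiple of $F$. The Seiberg--Witten basic classes of $X$ have the form $tF+\sum\pm E_i$ in real cohomology, and all the classes $\pm K_0+\sum\pm E_i$ are basic \cite{Br,FM}. By Taubes \cite{Ta}, the pairing with $[\omega]$ attains its maximum at exactly one basic class. If $a\cdot F=0$, the maximum would be attained at both $K_0+\sum\pm E_i$ and $-K_0+\sum\pm E_i$ for suitable signs. Therefore $a\cdot F\ne0$.

Let $h$ be the genus of $B$. If $b_1=2h$, then \eqref{base} finishes the proof. Otherwise $b_1=2h+2$, the Euler number of $X_0$ is zero, and there are classes $x,y\in H^1(X_0;\R)$ with $xy\cdot F=1$. Let $\alpha_1,\dots,\alpha_{2h}$ be a basis of $f^*H^1(B;\R)$. The $4h+2$ classes $xy$, $F$, $x\alpha_j$, $y\alpha_j$ have a nondegenerate intersection matrix, and $b_2(X_0)=4h+2$. So
\[
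a=A\,xy+A'F+xu+yv,\qquad u,v\in f^*H^1(B;\R),\quad A=a\cdot F\neq0 .
\]
Replace $x$ by $x-v/A$ and $y$ by $y+u/A$. Then $a=A\,xy+A''F$, with $2AA''=a^2>0$. The pairing $Q_\omega$ is now the direct sum of $A$ times the intersection form of $B$ and $A''$ times the standard form on $\langle x,y\rangle$. It is nondegenerate. \qed

\section{A null admissible triple}

We now prove Theorem~\ref{null}. Let $\Sigma$ have genus three. Cut it along two homologous curves, of class $c$, into subsurfaces $S_1$ and $S_2$ of genus one. Choose a symplectic basis $d,c,e_1,f_1,e_2,f_2$ of $H_1(\Sigma)$, with $d\cdot c=e_i\cdot f_i=1$ and $e_i,f_i$ carried by $S_i$. Let $T_v$ be a Dehn twist acting by $w\mapsto w+(w\cdot v)v$. Using curves in $S_i$, set
\[
\varphi_i=T_{e_i}\,T_{f_i+c}\,T_{f_i}^{-1}.
\]
These two diffeomorphisms have disjoint supports, so they commute. The map $N_i=(\varphi_i)_*-1$ acts by
\[
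d\mapsto f_i-e_i+c,\qquad f_i\mapsto-e_i,\qquad e_i\mapsto c,
\]
and kills the other basis elements. Hence $\ker N_1\cap\ker N_2=\langle c\rangle$.

Let $X$ be the $\Sigma$--bundle over $T^2$ with monodromies $\varphi_1$ and $\varphi_2$. Then $b_1(X)=3$ and $\chi(X)=0$. Pulling back by covers of $T^2$ multiplies the signature while $b_2$ stays bounded, so $\sigma(X)=0$. Thus $b^+=2$. The manifold $X$ is aspherical, hence minimal. A Thurston form on it has $K^2=0$ and $K\cdot F=4$, so the Kodaira dimension is one.

Identify $H^1(\Sigma)$ with $H_1(\Sigma)$. A basis of $H^1(X;\R)$ consists of the classes $x,y$ from the base, with $xy=F\ne0$, and a class $z$ restricting to $c$. The Leray spectral sequence identifies $F^\perp/\langle F\rangle$ with $H^1(\Z^2;H^1(\Sigma))$. Under this identification $xz$ and $yz$ are represented, up to sign, by the cocycles $(c,0)$ and $(0,c)$. These are the coboundaries of $e_1$ and $e_2$. So $xz=\lambda\,xy$ and $yz=\mu\,xy$ for some real $\lambda$ and $\mu$.

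After replacing $z$ by $z-\lambda y+\mu x$ we have
\[
xz=yz=0,\qquad xy=F\neq0 .
\]
Therefore $n(X)=1$. A symplectic form has degeneracy $1$ if $[\omega]\cdot F\neq0$, and degeneracy $3$ if $[\omega]\cdot F=0$. Thurston's forms are of the first kind. Since $b^+=2$, there is a class $a$ with $a\cdot F=0$ and $a^2>0$. Theorem~\ref{thurston} with $b=0$ then gives forms of the second kind. \qed

\medskip
The proof of Theorem~\ref{main} uses holomorphic forms, but its conclusion can be asked of any symplectic manifold.

\begin{question}
Does every symplectic 4--manifold of Kodaira dimension two with $b^+>1$ and $b_1>0$ carry a symplectic form of positive degeneracy?
\end{question}

\begin{thebibliography}{BHPV}
\bibitem[BL]{BL} S. Baldridge, T.-J. Li, \emph{Geography of symplectic 4--manifolds with Kodaira dimension one}, Algebr. Geom. Topol. 5 (2005), 355--368.
\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
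\bibitem[Br]{Br} R. Brussee, \emph{The canonical class and the $C^\infty$ properties of K\"ahler surfaces}, New York J. Math. 2 (1996).
\bibitem[Ch]{Cho} Y. Cho, \emph{Hard Lefschetz property of symplectic structures on compact K\"ahler manifolds}, Trans. Amer. Math. Soc. 368 (2016); arXiv:1403.1418.
\bibitem[DP]{DP} J.-P. Demailly, M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem[DS]{DS} S. Donaldson, I. Smith, \emph{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology 42 (2003).
\bibitem[DL]{DL} J. Dorfmeister, T.-J. Li, \emph{The relative symplectic cone and $T^2$--fibrations}, J. Symplectic Geom. 8 (2010).
\bibitem[Dr]{Dr} T. Dr\u aghici, \emph{The K\"ahler cone versus the symplectic cone}, Bull. Math. Soc. Sci. Math. Roumanie 42 (1999).
\bibitem[FM]{FM} R. Friedman, J. Morgan, \emph{Algebraic surfaces and Seiberg--Witten invariants}, J. Algebraic Geom. 6 (1997).
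\bibitem[Go]{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem[GS]{GS} R. Gompf, A. Stipsicz, \emph{4--manifolds and Kirby calculus}, Amer. Math. Soc., 1999.
\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem[Ko]{Ko} K. Konno, \emph{Canonical fixed parts of fibred algebraic surfaces}, Tohoku Math. J. 62 (2010).
\bibitem[Li]{Li} T.-J. Li, \emph{The space of symplectic structures on closed 4--manifolds}, arXiv:0805.2931.
\bibitem[LL]{LL} T.-J. Li, A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4--manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).
\bibitem[LN]{LN} T.-J. Li, S. Ning, \emph{The spaces of K\"ahler and holomorphically tamed symplectic forms on closed 4--manifolds}, arXiv:2607.18778.
\bibitem[LU]{LU} T.-J. Li, M. Usher, \emph{Symplectic forms and surfaces of negative square}, J. Symplectic Geom. 4 (2006), 71--91.
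\bibitem[Ta]{Ta} C. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).
\bibitem[Th]{Th} W. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976).
\bibitem[Ya]{Yan} D. Yan, \emph{Hodge structure on symplectic manifolds}, Adv. Math. 120 (1996).
\end{thebibliography}

\end{document}
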